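\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Space forms in linear codimension]{Isometric embeddings in linear codimension of\\ spherical space forms and flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C42, 53B25}

\begin{abstract}
We prove that every closed $n$-manifold of constant positive curvature, and every flat $n$-torus, has a smooth isometric embedding into a Euclidean space of dimension linear in $n$. This is the optimal order of growth. The round $\RP^n$ immerses isometrically into $\R^{3n+3}$ and embeds isometrically into $\R^{4n+4}$.
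\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Nash \cite{na}, every closed Riemannian manifold $M^n$ has a smooth isometric embedding into some Euclidean space. The work of Gromov \cite{gr1} and G\"unther \cite{gu} brings the dimension of that space down to $n^2/2+O(n)$, and a generic metric needs $n(n+1)/2$ dimensions even locally \cite{gr}.

A classical problem is to find the dimension needed by manifolds of constant curvature; see the surveys \cite{gr} and \cite{bo}. For nonnegative curvature the problem is purely global, and the known obstructions are linear in $n$. Tompkins \cite{to1} proved that no closed flat $n$-manifold immerses isometrically into $\R^{2n-1}$, and Moore \cite{mo2} proved the same for spherical space forms that are not simply connected. The known constructions are quadratic, apart from special cases such as spheres and rectangular tori. The Veronese embedding of the round $\RP^n$ uses $n(n+3)/2$ dimensions. It is one of the standard embeddings of symmetric spaces \cite{ko}, several of which were shown by Agaoka and Kaneda to have the least possible dimension \cite{ak}. For an arbitrary flat torus, Gromov \cite[1.B]{gr2} gives an isometric immersion into dimension $n(n+1)/2+n+1$. The case $n=2$ is covered by the recent theorem that all closed surfaces immerse isometrically into $\R^4$ \cite{oa}. For large $n$ we know of no earlier bound of order $o(n^2)$, either for $\RP^n$ or for general flat tori.

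In this paper we show that the true order of growth is linear. The round $\RP^n$ immerses isometrically into $\R^{3n+3}$, every flat torus embeds isometrically into $\R^{8n+4}$, and every spherical space form embeds isometrically into $\R^{Cn}$, where $C$ depends neither on $n$ nor on the fundamental group. Precise statements are in Section~3.

Our construction is related to the analysis by Dajczer and Tojeiro \cite{dt} of how an isometric immersion of a product can fail to split. By Moore's lemma \cite{mo1}, the failure is measured by the mixed part of the second fundamental form. They observe that when this part spans a line (their type $B$), it couples a single direction of one factor with a single direction of the other. For Riemannian products in Euclidean codimension two, their type $B_2$ consists of cylinders over flat surfaces in $\R^4$. Thus a coupling of this kind reaches only one pair of directions, but it costs only two normal directions, however large the factors are.

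Similar couplings appear in our construction. On a space form, the metric is a sum of $O(n)$ squares of differentials of functions, some single-valued and some not. The monodromy of the latter can be removed by coupling each of them with each of the former. This takes a quadratic number of couplings. However, those involving one single-valued function can be placed over disjoint intervals of its values, and then they share their normal directions. The construction is explicit and uses no implicit function theorem. An early instance of the removal of monodromy by a flat surface in $\R^4$ is the flat Klein bottle of Tompkins \cite{to2}.

The method also shows that passing from a closed Riemannian manifold to a quotient of bounded degree multiplies the embedding dimension by at most a constant.

\section{Preliminaries}

All maps are of class $C^\infty$. For $F\colon M\to\R^N$ we write $|dF|^2$ for the induced symmetric tensor, so that $F$ is an isometric immersion of $(M,g)$ when $|dF|^2=g$. We denote by $\emb(M)$ the least $N$ such that $M$ embeds isometrically into $\R^N$. Rescaling the metric does not change this number.

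A \emph{flat bundle} is a Euclidean vector bundle $E$ with a flat metric connection. For a section $p$ we put $|dp|^2=\langle\nabla p,\nabla p\rangle$. A \emph{trivialization} over an open set $U$ always means a parallel fiberwise isometry $\phi\colon E|_U\to\R^r$. If $M=X/\Lambda$ for a group $\Lambda$ of deck transformations, an equivariant map from $X$ to an orthogonal representation of $\Lambda$ is a section of a flat bundle over $M$.

Fix vertices $v_0,\dots,v_r\in\R^r$ of a regular simplex centered at the origin, with $|v_i|^2=r$. Then $\langle v_i,v_l\rangle=-1$ for $i\ne l$. For $\xi\in\R^{r+1}$ set
$$
\bar\xi=\frac1{r+1}\sum_i\xi_i\in\R,\qquad \hat\xi=\frac1{r+1}\sum_i\xi_iv_i\in\R^r.
$$
The map $\xi\mapsto(\bar\xi,\hat\xi)$ is a linear isomorphism, and
\begin{equation}\label{eq:simplex}
\xi_i=\bar\xi+\langle v_i,\hat\xi\rangle,\qquad \frac{|\xi|^2}{r+1}=\bar\xi^{\,2}+|\hat\xi|^2.
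\end{equation}
Functions of one variable are applied to $\xi$ entry by entry. If $f$ is $\mu$-Lipschitz on an interval containing all the $\xi_i$, then \eqref{eq:simplex}, applied to the vector with entries $f(\xi_i)-f(\bar\xi)$, gives
\begin{equation}\label{eq:lip}
|\widehat{f(\xi)}|\le\mu|\hat\xi|.
\end{equation}

The next lemma trades the radius of a rotational map for its frequency, an idea that goes back to Blanu\v sa \cite{bl}.

\begin{lemma}\label{le:disc}
Let $m,m_1\ge1$ be integers, $0<s_0<1$ and $\e>0$. On the disc $\{z=se^{\I\theta}:s\le1\}$ there are smooth functions
$$
p=\rho_1(s)e^{\I\theta},\quad q=\rho_2(s)e^{2m\I\theta},\quad w=\rho_3(s)e^{m_1\I\theta},\quad h=h(s)
$$
with $|dz|^2=|dp|^2+|dq|^2+|dw|^2+dh^2$. For $s>0$ they satisfy $0<\rho_1\le\e$, $\rho_2>0$ and $h'>0$, and $\rho_2>s_0/(4m)$ for $s\ge s_0$. One may require either that $w=0$ or that $\rho_3>0$ for $s\ge s_0$.
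\end{lemma}

\begin{proof}
The metric identity amounts to
$$
\rho_1^2+4m^2\rho_2^2+m_1^2\rho_3^2=s^2,\qquad h'^2=1-\rho_1'^2-\rho_2'^2-\rho_3'^2.
$$
For $\delta>0$ put $u=s^2/(s^2+\delta^2)$, $\sigma=u^{m-1/2}$ and $\lambda=(2m-1)(1-u)$, so that $s\sigma'=\lambda\sigma$. Take
$$
\rho_1=s\sqrt{1-\sigma^2},\qquad \rho_2=s\sigma/(2m),\qquad\rho_3=0.
$$
Then $p$ and $q$ are smooth, and
$$
1-\rho_1'^2-\rho_2'^2=\sigma^2\Big(1+2\lambda-\frac{\lambda^2\sigma^2}{1-\sigma^2}-\frac{(1+\lambda)^2}{4m^2}\Big).
$$
From $1-\sigma^2=(1-u)(1+u+\dots+u^{2m-2})$ we get $\lambda\sigma^2\le1-\sigma^2\le\lambda$. Since also $1+\lambda\le2m$, the factor in parentheses is a positive smooth function of $s^2$. As $\sigma/s$ is a smooth function of $s^2$, so is $h$, and $h'>0$ for $s>0$. Moreover, $\rho_1^2\le s^2\lambda\le2m\delta^2$, and $\sigma\to1$ uniformly on $[s_0,1]$ as $\delta\to0$. A small $\delta$ settles the case $w=0$.

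For the other case, let $\rho_3$ vanish near $0$ and be positive on $[s_0,1]$, and replace $\rho_2$ by $(\rho_2^2-m_1^2\rho_3^2/(4m^2))^{1/2}$. If $\rho_3$ is multiplied by a small enough constant, all the strict inequalities persist, including the one needed to define $h$.
\end{proof}

We also need a consequence of the work of Burnside and Zassenhaus; see \cite[Theorems 5.4.1, 6.1.11 and 6.3.1]{wo} or \cite[Theorems 18.2 and 18.6]{pa}.

\begin{theorem}\label{thm:za}
A finite group that acts freely and orthogonally on a sphere has a subgroup of index at most $120$ of the form $\langle\alpha\rangle\rtimes\langle\beta\rangle$, where $\alpha$ and $\beta$ have coprime orders.
\end{theorem}

\section{The results}

We begin with projective spaces. Throughout, $n\ge2$.

\begin{theorem}\label{thm:rp}
The round $\RP^n$ admits an isometric immersion into $\R^{3n+3}$ and an isometric embedding into $\R^{4n+4}$.
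\end{theorem}

These dimensions are below that of the Veronese embedding for $n\ge5$ and $n\ge7$, respectively. In odd dimensions there are infinitely many spherical space forms, and one linear bound serves for all of them.

\begin{theorem}\label{thm:sph}
There is an absolute constant $C$ such that every closed connected manifold $M^n$ of constant positive curvature satisfies $\emb(M)\le Cn$. If $\pi_1(M)$ is cyclic, then $\emb(M)\le15(n+1)/2$.
\end{theorem}

\begin{theorem}\label{thm:tori}
Every flat $n$-torus admits an isometric embedding into $\R^{8n+4}$.
\end{theorem}

By the theorems of Tompkins \cite{to1} and Moore \cite{mo2} quoted in the introduction, all these manifolds except the sphere need at least $2n$ dimensions, even for an immersion. So the three theorems are optimal up to the constant factor.

The proof of Theorem \ref{thm:sph} uses the following result, in which nothing is assumed about the curvature.

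\begin{theorem}\label{thm:cover}
If $\tilde M\to M$ is a Riemannian covering of degree $d$ between closed manifolds, then $\emb(M)\le4d^4(d+5)\emb(\tilde M)$.
\end{theorem}

\begin{corollary}
A closed flat $n$-manifold with holonomy group of order $d$ embeds isometrically into a Euclidean space of dimension $4d^4(d+5)(8n+4)$.
\end{corollary}

\begin{proof}
By Bieberbach's theorem \cite{wo}, it has a covering of degree $d$ by a flat torus. Apply Theorems \ref{thm:tori} and \ref{thm:cover}.
\end{proof}

\begin{remark}
No linear bound holds for immersions that respect the symmetry of the metric. The components of an $SO(n+1)$-equivariant immersion of $\RP^n$ span a space containing all spherical harmonics of some even degree $\ge2$, which has dimension at least $n(n+3)/2$. A translation-equivariant immersion of $\R^n/\Z^n$ into $\R^N$ induces a combination of at most $N/2$ squares of integral linear forms. For almost every flat metric this forces $N\ge n(n+1)$.
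\end{remark}

We do not determine the best constants, and our value of $C$ is very large. We also leave open whether a linear bound holds for closed hyperbolic manifolds, or for flat manifolds with arbitrary holonomy.

All four theorems rest on Proposition \ref{prop:main}, which replaces small sections of flat bundles by single-valued maps inducing the same metric. It requires a supply of functions whose positivity sets trivialize the bundles. These are found in Section~5 for finite quotients and in Section~6 for tori.

\section{Immersions of flat bundles}

We first construct a single coupling. It is an isometric immersion of a Riemannian product that moves the second factor from one copy of $\R^r$ to another as the first coordinate grows, and never uses both copies at once. Let $B$ be the closed ball of radius $1/\sqrt r$ in $\R^r$, and let $e_1=(1,0,\dots,0)\in\R^{r+2}$. For $(u,P)\in\R\times B$ put
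$$
\xi_i=u+\langle v_i,P\rangle,\qquad 0\le i\le r.
$$
Then $\bar\xi=u$, $\hat\xi=P$ and $|\xi_i-u|\le1$. We call $(u,P)$ \emph{early} if some $\xi_i\le0$.

\begin{lemma}\label{le:gate}
Given $0<\mu<1$, there is an isometric immersion
$$
(A,C,\Theta)\colon\R\times B\to\R^r\times\R^r\times\R^{r+2}
$$
with the following properties.
\begin{itemize}
\item[$(i)$] $|A(u,P)|\le|P|$ and $C(u,0)=0$.
\item[$(ii)$] $A=P$ for $u\le-1$, $A=0$ for $u\ge4$, and $C=0$ for $u\le5$.
\item[$(iii)$] $\Theta-ue_1$ is zero for $u\le-1$ and constant for $u\ge10$.
\item[$(iv)$] For some linear function $\mathcal L$, the function $\mathcal L\circ\Theta$ is strictly increasing in $u$. The value $\Theta(u,P)$ determines $u$, and it determines whether $(u,P)$ is early.
\item[$(v)$] At early points, $u\le1$ and $|A-P|\le\mu|P|$. At the other points, $P$ is determined by $\Theta$ if $u<8$, and by $(\Theta,C)$ if $u\ge8$.
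\end{itemize}
\end{lemma}

\begin{proof}
Choose a smooth nondecreasing function $\vartheta$ that equals $0$ exactly on $(-\infty,0]$, equals $\pi/2$ on $[3,6]$, equals $\pi$ exactly on $[9,\infty)$, and has $\cos\vartheta(2)\ge1-\mu$. Define smooth functions $a,b,c$, vanishing at $0$, by
$$
a'=\max(\cos\vartheta,0),\qquad b'=\sin\vartheta,\qquad c'=\max(-\cos\vartheta,0).
$$
Thus $a'^2+b'^2+c'^2=1$. Set
$$
A=\widehat{a(\xi)},\qquad C=\widehat{c(\xi)},\qquad
\Theta=\Big(\overline{a(\xi)}+\overline{c(\xi)},\ \frac{b(\xi)}{\sqrt{r+1}}\Big).
$$
The function $\overline{a(\xi)}$ is constant for $u\ge4$, and $\overline{c(\xi)}$ vanishes for $u\le5$. Hence at each point one of their differentials is zero, and \eqref{eq:simplex} gives
\begin{align*}
|dA|^2+|dC|^2+|d\Theta|^2&=\frac{|d(a(\xi))|^2+|d(b(\xi))|^2+|d(c(\xi))|^2}{r+1}\\
&=\frac{|d\xi|^2}{r+1}=du^2+|dP|^2.
\end{align*}
Property $(i)$ follows from \eqref{eq:lip}, and $(ii)$ and $(iii)$ from $|\xi_i-u|\le1$.

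For $(iv)$, take $\mathcal L\circ\Theta=\overline{(a+b+c)(\xi)}$. Since $(a+c)'=1$ on the two half-lines where $b$ is constant, the number $b(\xi_i)$ determines $(a+c)(\xi_i)-\xi_i$. So $\Theta$ determines $\bar\xi=u$. Also, $\xi_i\le0$ if and only if $b(\xi_i)=0$.

At an early point $u\le1$ and all $\xi_i\le2$. The function $s-a(s)$ is $\mu$-Lipschitz on $(-\infty,2]$, so $|A-P|\le\mu|P|$ by \eqref{eq:lip}. Now let all $\xi_i$ be positive. If $u<8$, they lie in $(0,9)$, where $b$ is injective. If $u\ge8$, then $a(\xi_i)=a(3)$, so $(\Theta,C)$ determines both $b(\xi)$ and $c(\xi)$. As $b+c$ is injective on $(0,\infty)$, this proves $(v)$.
\end{proof}

\begin{remark}
For $r=1$, each of the pieces $u<5$ and $u>4$ is a flat surface in $\R^4$, namely a product of two plane curves with parameters proportional to $u+P$ and $u-P$. Where both curves have nonzero curvature, it is of type $B_2$ in the sense of \cite{dt} with respect to the product $\R\times B$.
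\end{remark}

We now combine many couplings. The point is that the dimension of the target grows like $|J|+|K|$, although $|J||K|$ couplings are used.

\begin{proposition}\label{prop:main}
Let $J$ and $K$ be finite sets, $T>0$ and $0<\eta<1$. Let $t_k$, $k\in K$, be smooth functions on a manifold $M$ with $\max_kt_k\ge T$ everywhere. For $j\in J$, let $p_j$ be a section of a flat bundle $E_j$ of rank $r$ with
\begin{equation}\label{eq:small}
|p_j|\le\frac{T}{12(|J|+1)\sqrt r}.
\end{equation}
Suppose given trivializations $\phi_{jk}$ of $E_j$ over $\{t_k>0\}$, and for each $j$ a total order $<_j$ on $K$. Then there are maps $G_k\colon M\to\R^{r+2}$ and $D_j\colon M\to\R^r$ such that $F=((G_k)_{k\in K},(D_j)_{j\in J})$ has the following properties.
\begin{itemize}
\item[$(i)$] $|dF|^2=\sum_kdt_k^2+\sum_j|dp_j|^2$.
\item[$(ii)$] $D_j$ vanishes wherever $p_j$ does, and the last component of $G_k$ vanishes on a neighborhood of $\{t_k\le0\}$.
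\item[$(iii)$] If $F(x)=F(y)$, then $t_k(x)=t_k(y)$ for all $k$. Moreover, for each $j$ there is $k=k(j)$ such that $t_k(x)>0$, no $k'<_jk$ has $t_{k'}(x)\ge T$, and
$$
|\phi_{jk}p_j(x)-\phi_{jk}p_j(y)|\le\eta\,(|p_j(x)|+|p_j(y)|).
$$
\end{itemize}
\end{proposition}

\begin{proof}
After rescaling all $t_k$ and $p_j$ by one factor, we may assume that $T=12(|J|+1)$ and $|p_j|\le1/\sqrt r$. Apply Lemma \ref{le:gate} with $\mu=\eta/|K|$. For each $k$, choose a bijection $j\mapsto\tau_{jk}$ from $J$ onto $\{12,24,\dots,12|J|\}$, and put $u_{jk}=t_k-\tau_{jk}$. For fixed $k$, the intervals $I_{jk}=[\tau_{jk}-1,\tau_{jk}+10]$ are pairwise disjoint.

Fix $j$ and go through $K$ in the order $<_j$, defining sections $P_{jk}$ and $P^+_{jk}$ of $E_j$ as follows. For the first $k$ let $P_{jk}=p_j$. For any other $k$ let $P_{jk}=P^+_{jk'}$, where $k'$ is its predecessor. On $\{t_k>0\}$ set
$$
(\phi_{jk}P^+_{jk},\,C_{jk},\,\Theta_{jk})=(A,C,\Theta)(u_{jk},\phi_{jk}P_{jk}).
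$$
This makes sense because $|P_{jk}|\le|p_j|$ by Lemma \ref{le:gate}-$(i)$. Where $0<t_k<11$ we have $P^+_{jk}=P_{jk}$, $C_{jk}=0$ and $\Theta_{jk}=u_{jk}e_1$, and these formulas extend the three maps smoothly to $M$. By the lemma,
\begin{equation}\label{eq:step}
|dC_{jk}|^2+|d\Theta_{jk}|^2-dt_k^2=|dP_{jk}|^2-|dP^+_{jk}|^2.
\end{equation}
Define
$$
G_k=t_ke_1+\sum_j(\Theta_{jk}-u_{jk}e_1),\qquad D_j=\sum_kC_{jk}.
$$
Then $(ii)$ is clear.

The $j$-th summand in $G_k$ is locally constant where $t_k\notin I_{jk}$. So near any point all summands but at most one are constant, and
\begin{equation}\label{eq:G}
|dG_k|^2=dt_k^2+\sum_j(|d\Theta_{jk}|^2-dt_k^2).
\end{equation}
Next fix $j$ and $x\in M$. Let $k$ be the first index for $<_j$ with $u_{jk}(x)>9/2$; it exists because $\max_kt_k\ge T$. Near $x$ we have $C_{jk'}=0$ for $k'<_jk$, since $u_{jk'}<5$. We also have $P^+_{jk}=0$ near $x$, since $u_{jk}>4$. Hence $P^+_{jk'}$ and $C_{jk'}$ vanish near $x$ for all $k'>_jk$. It follows that
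\begin{equation}\label{eq:D}
|dD_j|^2=\sum_k|dC_{jk}|^2,
\end{equation}
and that the last of the sections $P^+_{jk}$ vanishes identically. The sum of the right-hand sides of \eqref{eq:step} over $k$ is therefore $|dp_j|^2$. Together with \eqref{eq:G} and \eqref{eq:D}, this gives $(i)$.

Suppose that $F(x)=F(y)$. If the vectors $\phi_{jk}P_{jk}$ are held fixed, then $\mathcal L(G_k)$ is a strictly increasing function of $t_k$, whose values outside the interiors of the $I_{jk}$ do not depend on those vectors. So either $t_k(x)=t_k(y)$, or both numbers lie in the same $I_{jk}$. In the latter case $\Theta_{jk}(x)=\Theta_{jk}(y)$, and again $t_k(x)=t_k(y)$ by Lemma \ref{le:gate}-$(iv)$. Since $t_k$ determines all summands of $G_k$ but at most one, we get $\Theta_{jk}(x)=\Theta_{jk}(y)$ for all $j,k$.

Fix $j$. Call $k$ early if $t_k(x)\le0$ or if $(u_{jk},\phi_{jk}P_{jk})$ is early at $x$. By Lemma~\ref{le:gate}-$(iv)$, using $y$ instead of $x$ gives the same notion. An index with $t_k(x)\ge T$ is not early. Let $k$ be the first index for $<_j$ that is not early. By Lemma \ref{le:gate}-$(v)$,
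$$
|P_{jk}-p_j|\le|K|\mu|p_j|=\eta|p_j|\quad\text{at $x$ and at $y$.}
$$
If $u_{jk}(x)\ge8$, then $D_j=C_{jk}$ at both points, because the preceding indices have $u_{jk'}\le1$ and $P^+_{jk}=0$. So, whatever the value of $u_{jk}(x)$, Lemma \ref{le:gate}-$(v)$ yields $\phi_{jk}P_{jk}(x)=\phi_{jk}P_{jk}(y)$. This proves $(iii)$.
\end{proof}

\section{Immersions of finite quotients}

\begin{proof}[Proof of Theorem \ref{thm:rp}]
Index the coordinates of $\Sf^n\subset\R^{n+1}$ by $J=K=\Z_{n+1}$, and let $<_j$ be the order $j+1,j+2,\dots,j+n+1$. Let $(t,p)\colon\R\to\R^2$ be a unit speed curve with $t$ even, $p$ odd and $t(0)\le0$. Then $t_k=t(x_k)$ is a function on $\RP^n$, while $p_j=p(x_j)$ is a section of the nontrivial flat line bundle. Multiplication by $\sgn x_k$ trivializes this bundle over $\{t_k>0\}$, and the round metric is
$$
\sum_kdx_k^2=\sum_kdt_k^2+\sum_j|dp_j|^2.
$$
We apply Proposition \ref{prop:main} with $r=1$, $T=1/(2\sqrt{n+1})$ and $\eta=1/2$ to two such curves. Both satisfy $t(s)\ge|s|-3\e$ and $|p|\le2\e$. Hence, for small $\e$, the hypotheses hold and we obtain an isometric immersion $F\colon\RP^n\to\R^{4n+4}$.

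For the embedding take
$$
t(s)=\e\log\cosh(s/\e),\qquad p(s)=\e\arctan\sinh(s/\e).
$$
If $F(x)=F(y)$, then $y_k=\sigma_kx_k$ with $\sigma_k=\pm1$. If $x_j\ne0$, then $p(x_j)\ne0$, and the inequality in Proposition \ref{prop:main}-$(iii)$ reads $|1-\sigma_j\sigma_{k(j)}|\le1$. So $\sigma_j=\sigma_{k(j)}$, and $x_{k(j)}\ne0$. Fix $k_0$ with $t_{k_0}(x)\ge T$. For $j\ne k_0$, the index $k(j)$ lies in the cyclic interval $(j,k_0]$. Thus iteration of $j\mapsto k(j)$ leads to $k_0$, and $y=\sigma_{k_0}x$.

For the immersion, choose a smooth odd function $\vartheta$ with $\vartheta=\pi/2$ on $[1,\infty)$ and $\int_0^1\cos\vartheta=0$. Take
$$
t(s)=-\e+\int_0^s\sin\vartheta(v/\e)\,dv,\qquad p(s)=\int_0^s\cos\vartheta(v/\e)\,dv.
$$
If $t(s)>0$, then $|s|>\e$ and $p(s)=0$. By Proposition \ref{prop:main}-$(ii)$, near every point either $D_k$ or the last component of $G_k$ vanishes identically. Replacing these two components of $F$ by their sum does not change $|dF|^2$. Doing so for each $k$ leaves $3n+3$ components.
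\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Let $d\ge2$, and regard $\tilde M$ as a submanifold of $\R^N$. Choose linear forms $\ell_k$ on $\R^N$, indexed by a set $K$ of $2d^2N$ elements, any $N$ of which are independent. After composing them with a linear automorphism, we may assume that $\sum_k\ell_k(x)^2=|x|^2/2$. A nonzero vector is annihilated by fewer than $N$ of them. Hence, on any set of at most $2d$ points, some $\ell_k$ is injective.

Let $M'$ be the space of pairs $(x,y)$ of distinct points of $\tilde M$ in the same fiber. It covers $M$ with degree $d'=d(d-1)$, and we denote by $[\,\cdot\,]$ the average over its fibers. With $f_k=\ell_k(x)$ and $f_k^\pm=\ell_k(x\pm y)/2$, the metric of $M$ is
$$
g=\sum_k\big[df_k^2+(df_k^+)^2+(df_k^-)^2\big].
$$
By compactness there is $\delta>0$ such that over each point of $M$ some $k$ satisfies $|f_k^-|\ge\delta$ on the whole fiber. Choose $\psi\ge0$ supported in $(-\delta,\delta)$, with $\psi(0)>0$ and $|\psi'|<1$. Compose $f_k^-$ with a unit speed plane curve whose first component is $\psi$. Compose $f_k$ with a unit speed curve in $\R^{d+1}$ whose first $d$ components are $\kappa s,\dots,\kappa s^d$, with $\kappa>0$ small. Keeping the $f_k^+$, we obtain $(d+4)|K|$ functions $\varphi_j$ on $M'$ with
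$$
g=\sum_j[d\varphi_j^2]=\sum_j(d[\varphi_j])^2+\sum_j\big[(d(\varphi_j-[\varphi_j]))^2\big].
$$
The last sum is $\sum_j|dp_j|^2$ for $p_j=\e\exp(\I(\varphi_j-[\varphi_j])/\e)$. Here $p_j$ is viewed as a section of the flat bundle $E$ of complex functions on the fibers of $M'$, with the mean square norm. This bundle has rank $r=2d'$, and $|p_j|=\e$.

Put $T=\psi(0)/d'$ and $t_k=T-[\psi(f_k^-)]$. Then $\max_kt_k=T$. Where $t_k>0$, the form $\ell_k$ is injective on the fiber of $\tilde M$. It therefore orders that fiber, and this trivializes $E$. For small $\e$, Proposition \ref{prop:main} gives a map that, together with the $(d+3)|K|$ averages $[\varphi_j]$ not used in the $t_k$, is an isometric immersion of $M$. The number of components is
$$
\big((r+2)+(d+4)r+(d+3)\big)|K|=(d+5)(r+1)|K|\le4d^4(d+5)N.
$$
The averages $[f_k],\dots,[f_k^d]$ determine the set of values of $\ell_k$ on a fiber of $\tilde M$. As some $\ell_k$ is injective on the union of any two fibers, the immersion is injective.
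\end{proof}

For cyclic groups we need a bound independent of the order. Let a cyclic group $\Lambda$ of order $m$ act diagonally on $\C^J$ by characters $\chi_j$. Assume that $\chi_j$ is faithful for $j$ in a subset $J_0$ of $\nu\ge1$ elements, which we identify with $\Z_\nu$. For $0<s_0<1$, the group acts freely on
$$
X=\Big\{z\in\C^J:\ \max_{j\in J}|z_j|<1,\ \max_{j\in J_0}|z_j|>s_0\Big\}.
$$

\begin{proposition}\label{prop:cyclic}
With these notations, the following hold.
\begin{itemize}
\item[$(i)$] There is an injective isometric immersion $F\colon X/\Lambda\to\R^{5|J|+10\nu}$.
\item[$(ii)$] Suppose that $J=J_0$. Let $H$ be a group of linear maps $\gamma$ of the form $(\gamma z)_{j+a}=\zeta_jz_j$, with $a\in\Z_\nu$ and $\zeta_j^m=1$, whose elements with $a=0$ are those of $\Lambda$. Given $m_1\ge1$, there are an injective map $F\colon X/\Lambda\to(\R^{15})^J$ and a nowhere zero map $W=(w(z_j))_j\colon X\to\C^J$ such that
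$$
|dz|^2=|dF|^2+|dW|^2.
$$
The map $F$ is equivariant for the action of $H$ that permutes the factors $\R^{15}$, and $w(\zeta z)=\zeta^{m_1}w(z)$ for $|\zeta|=1$.
\end{itemize}
\end{proposition}

\begin{proof}
Take $p,q,w,h$ from Lemma \ref{le:disc}, with $w=0$ in case $(i)$ and with $\rho_3>0$ on $[s_0,1]$ in case $(ii)$. Then $p_j=p(z_j)$ is a section of the flat bundle $E_j$ of rank two over $X/\Lambda$ defined by $\chi_j$, whereas $q(z_j)$ and $h(|z_j|)$ are invariant. For $k=(l,i)\in K=J_0\times\{1,2,3\}$ put
$$
t_k=\sqrt{2/3}\;\mathrm{Re}\big(e^{2\pi i\I/3}q(z_l)\big).
$$
Then $\sum_idt_{(l,i)}^2=|dq(z_l)|^2$ and $\max_kt_k\ge T=s_0/(10m)$. As $T$ does not depend on $\e$, we may assume \eqref{eq:small}.

The condition $t_k>0$ confines $z_l$ to $2m$ disjoint open sectors, which $\Lambda$ permutes freely. Choose one sector from each orbit. Let $\lambda\in\Lambda$ be the element that moves $z_l$ into a chosen sector, and put $\phi_{jk}(z)=\chi_j(\lambda)$. This function is locally constant, depends only on $z_l$, takes values in the $m$-th roots of unity, and satisfies
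\begin{equation}\label{eq:phi}
\phi_{jk}(\lambda z)=\chi_j(\lambda)^{-1}\phi_{jk}(z)\quad\text{for all }\lambda\in\Lambda.
\end{equation}
Multiplication by $\phi_{jk}$ therefore trivializes $E_j$ over $\{t_k>0\}$. For $j\in J_0$, let $<_j$ order the pairs $(l,i)$ lexicographically, with $l$ running through $j+1,\dots,j+\nu$. For the other $j$ take any order. Apply Proposition \ref{prop:main} with $\eta<\sin(\pi/(2m))$. Let $F$ consist of the resulting map, all the $h(|z_j|)$, and the $q(z_j)$ with $j\notin J_0$. It has
$$
12\nu+2|J|+|J|+2(|J|-\nu)=5|J|+10\nu
$$
components, and $|dF|^2=|dz|^2-|dW|^2$.

Suppose that $F(z)=F(z')$. Then $|z_j|=|z'_j|$ and $q(z_j)=q(z_j')$ for all $j$, so $z_j'/z_j$ is a $2m$-th root of unity whenever $z_j\ne0$. For such $j$, write $k(j)=k=(l,i)$. By Proposition \ref{prop:main}-$(iii)$ and the choice of $\eta$,
\begin{equation}\label{eq:link}
\phi_{jk}(z')z_j'=\phi_{jk}(z)z_j.
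\end{equation}
In particular, if $j\in J_0$ then $z_j'=\chi_j(\lambda_j)z_j$ for a unique $\lambda_j\in\Lambda$. This applies to $l$, since $t_k>0$ forces $z_l\neq0$. Thus $\phi_{jk}(z')=\phi_{jk}(\lambda_lz)$, and \eqref{eq:phi} and \eqref{eq:link} give $z_j'=\chi_j(\lambda_l)z_j$. Fix $(l_0,i_0)$ with $t_{(l_0,i_0)}(z)\ge T$. As in the proof of Theorem~\ref{thm:rp}, iteration of $j\mapsto l$ leads to $l_0$. Hence $z'=\lambda_{l_0}z$, and $F$ is injective on $X/\Lambda$.

It remains to make $F$ equivariant in case $(ii)$. Let $H$ act on $J$ and $K$ through the translations by $a$. Then $t_{\gamma k}(\gamma z)=t_k(z)$, and $\gamma$ carries $<_j$ to $<_{\gamma j}$. In the proof of Proposition \ref{prop:main}, choose $\tau_{j,(l,i)}$ to depend only on $j-l$. The stabilizer of each pair $(j,k)$ is $\Lambda$. By \eqref{eq:phi}, we can therefore keep $\phi_{jk}$ for one pair in each orbit and redefine the others by
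$$
\zeta_j\,\phi_{\gamma j,\gamma k}(\gamma z)=\phi_{jk}(z).
$$
Since $\Lambda$ is normal in $H$, the new functions have all the properties of $\phi_{jk}$ used above. Induction along $<_j$ now gives $P_{\gamma j,\gamma k}(\gamma z)=\zeta_jP_{jk}(z)$. So $G_{\gamma k}(\gamma z)=G_k(z)$ and $D_{\gamma j}(\gamma z)=D_j(z)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sph}]
Write $M=\Sf^n/G$, where the sphere has radius $1/2$. If $G$ is cyclic of order at least three, it acts diagonally on $\R^{n+1}=\C^{(n+1)/2}$ by faithful characters, and Proposition \ref{prop:cyclic}-$(i)$ gives $\emb(M)\le15(n+1)/2$. The case $|G|=2$ is Theorem \ref{thm:rp}.

In general, by Theorems \ref{thm:za} and \ref{thm:cover} it suffices to prove that
\begin{equation}\label{eq:90}
\emb(\Sf^n/H)\le90(n+1)
\end{equation}
for $H=\langle\alpha\rangle\rtimes\langle\beta\rangle$ acting freely, where $\alpha$ and $\beta$ have coprime orders $m_1$ and $m_2$. Put $\nu=n+1$. The complexified action on $\C^\nu$ is free away from the origin.

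Let $d$ be the order of the automorphism of $\langle\alpha\rangle$ induced by $\beta$. Then $\Lambda=\langle\alpha,\beta^d\rangle$ is a cyclic normal subgroup, of order $m$ say, and it acts on $\C^\nu$ by faithful characters. The group $H/\Lambda\cong\Z_d$ acts faithfully on $\Lambda$, so it permutes the eigenspaces of $\Lambda$ freely. Choose an orthonormal basis in one eigenspace from each orbit, and apply $1,\beta,\dots,\beta^{d-1}$ to it. The resulting basis of $\C^\nu$ can be indexed by $\Z_\nu$ so that $\beta$ shifts the index by $\nu/d$. The nonzero entries of the matrix of $\beta$ are $1$ and eigenvalues of $\beta^d\in\Lambda$. Hence Proposition \ref{prop:cyclic}-$(ii)$ applies, with $s_0$ small, and gives an isometric immersion
$$
U=(F,W)\colon\Sf^n\to\R^{15\nu}\oplus\C^\nu\subset\C^{16\nu}.
$$

For $\gamma\in H$ we have $W(\gamma z)=\gamma'W(z)$, where $\gamma'$ is obtained from the matrix of $\gamma$ by raising each entry to the power $m_1$. Clearly $\alpha'=1$. The nonzero entries of $\beta$ are $m_2$-th roots of unity and $\gcd(m_1,m_2)=1$, so $\beta'$ is a Galois conjugate of $\beta$. All eigenvalues of $\beta$ are primitive $m_2$-th roots of unity, because the action is free. The same is then true of $\beta'$.

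Thus $U$ is $\alpha$-invariant, and equivariant for a unitary action of $\langle\beta\rangle$ on $\C^{16\nu}$. Diagonalize this action on each of the two summands. The last $\nu$ coordinates have faithful characters and no common zero on the compact set $U(\Sf^n)$. After a homothety, Proposition \ref{prop:cyclic}-$(i)$ gives an isometric immersion $F'$ of a neighborhood of that set into $\R^{90\nu}$ whose fibers are the orbits of $\langle\beta\rangle$. So $F'\circ U$ is isometric and $H$-invariant. If it takes the same value at $z$ and $z'$, then $F(z')=F(\beta^iz)$ for some $i$, whence $z'\in\Lambda\beta^iz$. This proves \eqref{eq:90}.
\end{proof}

\section{Immersions of flat tori}

On a torus, no condition on a single angle defines a simply connected set. We therefore use $n+1$ auxiliary variables, the $k$-th of which is lowered whenever one of the $n$ angles is near a marked point $a_k$. This is done by another coupling of type~$B$.

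\begin{lemma}\label{le:count}
Given $L>0$, there are numbers $0<nT\le\sigma$, points $a_0,\dots,a_n\in\R/L\Z$ and an injective isometric immersion
$$
\R/L\Z\times[-\sigma,\sigma]^{n+1}\to\R^2\times\R^{n+1},\qquad(\theta,y)\mapsto(Z,y'),
$$
such that $y_k-T\le y_k'\le y_k$ for all $k$, with $y_k'\ne y_k$ for at most one $k$, and $y_k'=y_k-T$ if $\theta=a_k$.
\end{lemma}

\begin{proof}
Put $\sigma=L/(100(n+1))$ and $a_k=(10k+5)\sigma$. Let $\psi\ge0$ be a nonzero function supported in $(0,\sigma)$ with $|\psi'|<1$, and set
$$
\lambda(s)=\int_0^s\big(1-\sqrt{1-\psi'^2}\,\big),\qquad T=\lambda(\sigma)/2.
$$
Multiplying $\psi$ by a small constant, we get $nT\le\sigma$. For $|\theta-a_k|\le5\sigma$ let
$$
\xi=\theta+y_k-a_k+3\sigma,\qquad\zeta=\theta-y_k-a_k-2\sigma,
$$
and define $y_l'=y_l$ for $l\ne k$, together with
$$
y_k'=y_k-\frac{\lambda(\xi)-\lambda(\zeta)}2,\qquad
Z=\Big(\theta-2kT-\frac{\lambda(\xi)+\lambda(\zeta)}2,\ \frac{\psi(\xi)+\psi(\zeta)}{\sqrt2}\Big).
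$$
Since $\xi>\zeta$, and $\zeta<0<\sigma<\xi$ when $\theta=a_k$, the assertions about $y'$ hold. Near both ends of the interval we have $y'=y$. There $Z=(\theta-2kT,0)$ at the left end and $Z=(\theta-2(k+1)T,0)$ at the right end. So the pieces fit together smoothly for $0\le\theta\le L/10$.

On each piece we have, up to additive constants,
\begin{equation}\label{eq:diag}
Z_1+y_k'=\xi-\lambda(\xi),\qquad Z_1-y_k'=\zeta-\lambda(\zeta).
\end{equation}
As $\xi-\zeta\ge3\sigma$, the functions $\psi(\xi)$ and $\psi(\zeta)$ have disjoint supports. Therefore
$$
|dZ|^2+dy_k'^2=\tfrac12(d\xi^2+d\zeta^2)=d\theta^2+dy_k^2.
$$
By \eqref{eq:diag}, the map is injective on each piece. The function $Z_1$ is strictly increasing in $\theta$ and independent of $y$ at the ends of the pieces, so the map is injective on their union.

So far $Z$ takes values in a half-strip $[0,L']\times[0,\infty)$ with $L'<L/10$. For $L/10\le\theta\le L$ put $y'=y$, and let $Z(\theta)$ run with unit speed along an embedded arc of length $9L/10$ from $(L',0)$ to $(0,0)$. Choose the arc to have direction $(1,0)$ near its ends and to avoid the half-strip otherwise.
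\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tori}]
Let $g$ be a constant metric on $\R^n/\Z^n$, and put $\theta_i=Lx_i\in\R/L\Z$. For small $L>0$ there are real linear forms $\ell_1,\dots,\ell_n$ with
$$
g=\sum_id\theta_i^2+\sum_jd\ell_j^2.
$$
Start with $y^0=(T,\dots,T)$. For $i=1,\dots,n$, let $(Z^i,y^i)$ be the image of $(\theta_i,y^{i-1})$ under the map of Lemma \ref{le:count}. All entries stay in $[-\sigma,\sigma]$, because $nT\le\sigma$. Writing $y^n=(t_0,\dots,t_n)$, we obtain
$$
\sum_id\theta_i^2=\sum_i|dZ^i|^2+\sum_kdt_k^2.
$$
At each point at most $n$ of the $n+1$ entries have been changed, so $\max_kt_k=T$. If some $\theta_i$ equals $a_k$, then $t_k\le0$. Hence $\{t_k>0\}$ lies in the open cube $\{\theta_i\ne a_k\text{ for all }i\}$, over which every flat bundle is trivial.

Now $p_j=\e\exp(\I\ell_j/\e)$ is a section of a flat bundle of rank two, with $|p_j|=\e$ and $|dp_j|^2=d\ell_j^2$. For small $\e$, Proposition \ref{prop:main} gives a map $F$ into $\R^{4(n+1)+2n}$ such that $(Z^1,\dots,Z^n,F)$ is an isometric immersion into $\R^{8n+4}$. The map $F$ determines $y^n$, and $(Z^i,y^i)$ determines $(\theta_i,y^{i-1})$. So the immersion is injective.
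\end{proof}

\begin{thebibliography}{99}

\bibitem{ak} Y. Agaoka and E. Kaneda, \emph{Local isometric imbeddings of Riemannian symmetric spaces and their rigidity}, Sugaku Expositions 21 (2008), 33--54.

\bibitem{bl} D. Blanu\v sa, \emph{\"Uber die Einbettung hyperbolischer R\"aume in euklidische R\"aume}, Monatsh. Math. 59 (1955), 217--229.

\bibitem{bo} A. A. Borisenko, \emph{Isometric immersions of space forms into Riemannian and pseudo-Riemannian spaces of constant curvature}, Russian Math. Surveys 56 (2001), 425--497.

\bibitem{dt} M. Dajczer and R. Tojeiro, \emph{Isometric immersions in codimension two of warped products into space forms}, Illinois J. Math. 48 (2004), 711--746; arXiv:math/0407389.

\bibitem{gr1} M. Gromov, \emph{Partial Differential Relations}, Springer, 1986.

\bibitem{gr2} M. Gromov, \emph{Isometric immersions with controlled curvatures}, J. Assoc. Math. Res. 1 (2023); arXiv:2212.06122.

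\bibitem{gr} M. Gromov and V. Rokhlin, \emph{Embeddings and immersions in Riemannian geometry}, Russian Math. Surveys 25 (1970), no. 5, 1--57.

\bibitem{gu} M. G\"unther, \emph{Isometric embeddings of Riemannian manifolds}, Proc. Internat. Congress Math. (Kyoto, 1990), 1137--1143.

\bibitem{ko} S. Kobayashi, \emph{Isometric imbeddings of compact symmetric spaces}, T\^ohoku Math. J. 20 (1968), 21--25.

\bibitem{mo1} J. D. Moore, \emph{Isometric immersions of Riemannian products}, J. Differential Geom. 5 (1971), 159--168.

\bibitem{mo2} J. D. Moore, \emph{Euler characters and submanifolds of constant positive curvature}, Trans. Amer. Math. Soc. 354 (2002), 3815--3834.

\bibitem{na} J. Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. 63 (1956), 20--63.

\bibitem{oa} OpenAI, \emph{Smooth isometric immersions of closed surfaces into Euclidean four-space}, preprint, 2026, github.com/openai/math.

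\bibitem{pa} D. Passman, \emph{Permutation Groups}, Benjamin, 1968.

\bibitem{to1} C. Tompkins, \emph{Isometric embedding of flat manifolds in Euclidean space}, Duke Math. J. 5 (1939), 58--61.

\bibitem{to2} C. Tompkins, \emph{A flat Klein bottle isometrically embedded in Euclidean $4$-space}, Bull. Amer. Math. Soc. 47 (1941), 508.

\bibitem{wo} J. A. Wolf, \emph{Spaces of Constant Curvature}, 6th ed., AMS Chelsea, 2011.

\end{thebibliography}

\end{document}
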